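# Undirected vertex models and exactly solvable first passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Yang–Baxter integrable vertex model whose paths are not oriented and whose lattice has no time direction. Counting the paths that must be crossed between two points gives an undirected first passage percolation on $\mathbb Z^2$, with exponentially mixing weights and all the lattice symmetries. Our results are as follows.

1. The star–triangle move preserves the law of the random metric.
2. The leading eigenvalue of the transfer-matrix obeys a closed system of functional equations. Solving it gives the Derrida–Lebowitz function for passage times on cylinders.
3. The limit shape in the plane is the polar dual of an explicit elliptic curve.
4. In every direction, passage times deviate from their deterministic limit on the scale $N^{1/3}$, and geodesics wander at most $N^{2/3}$, up to logarithmic factors.

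## 1. Introduction

### 1.1. Preface

First passage percolation, introduced by Hammersley–Welsh in 1965, studies the metric obtained by giving random lengths to the edges of a lattice. Its two basic problems are to find the shape of large balls and the size of the fluctuations around that shape; see [ADH].

Integrable probability has solved both problems for *directed* models, whose geodesics never go back in time [Se, BDJ, Jo]. The coloured stochastic vertex models of Kuniba–Mangazeev–Maruyama–Okado [KMMO] and Borodin–Wheeler [BW] tie this solvability to the Yang–Baxter equation. Their height function plays the role of a distance, and Aggarwal–Corwin–Hegde [ACH] proved that it converges to the directed landscape. Time is built into these models, since a vertex is a Markov kernel from two incoming edges to two outgoing ones.

Progress on undirected models has come from other methods. Every symmetric convex body is the limit shape for some ergodic weights [HM]. For independent exponential weights, the preprint [OA] establishes strict convexity and differentiability of the shape, without identifying it. Fluctuation bounds for rotationally invariant models appear in [BSS2, AB]. The title of the research draft [Ar], which we have not examined, announces a directed landscape limit. We know of no Yang–Baxter integrable model of undirected first passage percolation in the literature. The purpose of this paper is to construct one and solve it.

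Several ingredients come from earlier work.

- The weights were found as a formal limit of Grimm's dilute Birman–Wenzl–Murakami $R$-matrix [Gr]. Our six-leg identity is close to Di Francesco's Fuss–Catalan solution [DF]. Moves that preserve crossing distances are classical [CGV].
- Finite-size inversion relations are a standard tool [Ba, Ni, CYSW]. Our analysis of them follows the ideas of [KBP, DL, PM].
- Chapter 5 uses the bond representation of [GP, RS] and the coding argument of [BS].
- The geometry in Chapter 6 follows [NP, BSS1, GH].

### 1.2. The model

Paths run along the edges of the square grid, at most one per edge. An *arc* NE at a vertex joins its north and east edges, and similarly for the other corners. Write $[u]=u-u^{-1}$, fix parameters $z,w$, and put $\tau=zw$. There are eight vertex states:

| empty | arc NE, or arc SW | arc NW, or arc SE | arcs NE and SW | arcs NW and SE | crossing |
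|:-:|:-:|:-:|:-:|:-:|:-:|
| $[\tau]$ | $[z]$ | $[w]$ | $[z]/w$ | $[w]/z$ | $[z][w]$ |

The weight of a configuration is the product of its vertex weights.

Label the faces by $\mathbb Z^2$. A *route* is a sequence of faces. A step across an edge costs $1$ if the edge is occupied and $0$ otherwise. At a vertex with two arcs, a route may also pass diagonally between the arcs at no cost. Let $|\Gamma|$ be the cost of a route $\Gamma$, and let $d(F,F')$ be the least cost of a route from $F$ to $F'$. Thus $d$ is the least number of paths crossed by a curve.

The last three weights add up to $[\tau]$. Reversing the arrows of an antiferroelectric ground state on the empty edges therefore gives the six-vertex model with weights $[w],[z],[\tau]$.

Our main results concern the isotropic case $z=w>1$, which is the F-model with $\mathsf c=z+z^{-1}>2$. Let $\mathbb P$ be its ordered Gibbs state corresponding to the fully occupied ground state, with the four-valent vertices resolved independently according to the table. Section 5.1 recalls the construction.

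The link with [BW] is the limit $w\to\infty$. A fully occupied vertex then becomes a crossing with probability $1-z^{-2}$, and the pair NW, SE otherwise. Colouring the paths and undoing repeated crossings gives the coloured stochastic six-vertex model at $q=0$.

### 1.3. Asymptotics in the plane

Let $k$ be the elliptic modulus with $\pi K/K'=\log\tau$, and set

$$A=\frac{2kK'}{\pi}=\prod_{m\ge1}\Big(\frac{\tau^m-1}{\tau^m+1}\Big)^2,\qquad f(s)=A\operatorname{sn}(K's/\pi).$$

Let $\mathcal E=\{A(\operatorname{sn}u,\operatorname{cd}u):u\in\mathbb R\}$. This is the oval of the curve $X^2+Y^2=1+k^2X^2Y^2$, dilated by $A$. We view its points as linear forms and define

$$\mu(v)=\max_{\ell\in\mathcal E}\ell(v).$$

Since $f'>0$ on $[0,\log\tau)$ and $f''<0$ on $(0,\log\tau]$, we have

$$f'(s)f''(\sigma)+f''(s)f'(\sigma)<0\qquad(s,\sigma\ge0,\ s+\sigma=\log\tau).\tag{1.1}$$

So $\mathcal E$ has positive curvature, and $\mu$ is a norm whose unit circle is analytic and positively curved.

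**Theorem 1.1.** *Let $z=w>1$. There is $C=C(z)$ such that the following hold for all $v\in\mathbb Z^2$ with $N=|v|$ large.*

*(i) With probability $1-O(N^{-m})$ for every $m$,*

$$|d(0,v)-\mu(v)|\le N^{1/3}\log^CN,$$

*and all geodesics from $0$ to $v$ stay within $N^{2/3}\log^CN$ of the line $\mathbb Rv$.*

*(ii) $\mathbb E\,d(0,v)-\mu(v)\ge N^{1/3}\log^{-C}N$.*

*(iii) For some $v'$ with $|v'-v|\le N^{2/3}\log^CN$, one has $\operatorname{Var}d(0,v')\ge N^{2/3}\log^{-C}N$.*

By Borel–Cantelli, rescaled balls converge almost surely to $\{\mu\le1\}$. Along the axes the time constant is $\prod_{m\ge1}\tanh^2(m\log z)$.

### 1.4. Asymptotics on cylinders

Let $p=(L_1,-L_2)$, where $L_1\ge L_2\ge0$ and $L=L_1+L_2$ is odd and large. Define $s,\sigma>0$ by

$$s+\sigma=\log\tau,\qquad L_1f(s)-L_2f(\sigma)=1.$$

Then $\ell=(f(s),f(\sigma))$ lies on $\mathcal E$ and $\ell(p)=1$.

Cut the cylinder $\mathbb Z^2/p\mathbb Z$ along a staircase crossing $L$ edges, and along its translate by $(0,n)$. On the resulting piece, take the measure given by our weights, summed over all boundary conditions with an odd number of occupied edges at each end. The *excess* of a route is its cost minus $\ell(\Delta)$, where $\Delta$ is the displacement of its lift. Let $X_n$ be the least excess of a route from bottom to top.

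Put

$$a=\frac{L_1f'(s)+L_2f'(\sigma)}2,\qquad \kappa=-\frac{L_1\big(f'(s)f''(\sigma)+f''(s)f'(\sigma)\big)}{4a}.$$

Then $a\asymp L$ and $\kappa\asymp1$. The Derrida–Lebowitz function [DL] is defined near $0$ by $\mathcal G(-\mathrm{Li}_{3/2}(-y))=-\mathrm{Li}_{5/2}(-y)$.

**Theorem 1.2.** *Let $z=w>1$. The limit $\psi(\gamma)=\lim_n n^{-1}\log\mathbb E e^{\gamma X_n}$ exists. There is $c_0>0$ such that, uniformly in $p$ and in real $|\gamma|\le c_0L^{-1/2}$,*

$$\psi(\gamma)=\frac{\kappa}{a\sqrt{8\pi a}}\,\mathcal G\big(\gamma\sqrt{8\pi a}\big)+O(L^{-2}).$$

### 1.5. A word about scope

Our weights are dependent, so the results say nothing about independent edge lengths. We do not prove a Tracy–Widom limit, and we claim no priority for the exponent $1/3$ in undirected models. The new feature is exact solvability. Apart from textbook facts, the only outside input to the proofs is Theorem 5.1.

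## 2. Local relations

We allow arbitrary arrangements of lines. Each angle at a vertex carries a parameter. Opposite angles have equal parameters, and adjacent ones have product $\tau$. In the table, the NE angle has parameter $z$. This description is invariant under rotating the vertex.

Call two configurations in a disc *equivalent* if they have the same occupied external edges (*legs*) and the same distances between boundary faces. Replacing a configuration by an equivalent one changes no distance outside the disc. The identities below mean that every equivalence class has the same total weight on both sides.

With at most two occupied legs there is one class. With four there are three, represented by a crossing and by the two pairs of arcs.

### 2.1. Unitarity

A vertex with $z=1$ equals $[\tau]$ times the picture that joins W to N and S to E. Likewise, $w=1$ joins S to W and N to E.

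**Lemma 2.1.** *A bigon with interior parameters $z$ and $z^{-1}$ equals $[\tau z][\tau/z]$ times two disjoint lines.*

*Proof.* Draw the bigon horizontally, and put $\delta=[\tau z][\tau/z]=[\tau]^2-[z]^2$. The empty boundary has weight $[\tau]^2-[z]^2$. A single path entering from the left must leave on the same side of the bigon, with weight $\delta$. Two legs at one end and none at the other give $[z][\tau]-[\tau][z]=0$.

With four occupied legs, the total weight is $[\tau]^2-[z]^2=\delta$. The class of two horizontal paths has weight $([\tau/z]/z)(z[\tau z])=\delta$. This class or the crossing class occurs exactly when neither vertex has an arc that turns back. Since $[w]/z+[z][w]=z[w]$, that event also has weight $\delta$. So the other two classes have weight zero. ∎

### 2.2. The star–triangle relation

**Proposition 2.2.** *Let three lines form a triangle with interior parameters satisfying $z_1z_2z_3=\tau$. The resulting weights on classes are invariant under the half-turn of the disc. In other words, the triangle may be flipped.*

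*Proof.* Let $\{i,j,l\}=\{1,2,3\}$. Let $O$ be the triangle, $P_i$ the face opposite to it at vertex $i$, and $Q_i$ the face across the side $jl$. The half-turn exchanges $P_i$ and $Q_i$. Write $\sim$ for distance zero, and set

$$w_i=z_jz_l,\qquad\alpha_i=\frac1{z_i^2-1},\qquad\beta_i=\frac1{w_i^2-1},\qquad S_i=1+\alpha_j+\alpha_l .$$

Then $\beta_iS_i=\alpha_j\alpha_l$.

We may take generic parameters and divide the weights at vertex $i$ by $[z_i][w_i]$. A crossing then has weight $1$. Two arcs have weight $\alpha_i$ if they leave the passage $O\sim P_i$, and $\beta_i$ if they leave $Q_j\sim Q_l$. A single arc has weight $w_i\beta_i$ at an angle with parameter $z_i$, and $z_i\alpha_i$ at an angle with parameter $w_i$.

*Six occupied legs.* The sides of $O$ are all occupied or all empty. The boundary metric is generated by unit steps around the boundary together with one of the following sets of shortcuts.

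| Shortcuts | Total weight |
|:--|:--|
| none | $1$ |
| $d(P_i,Q_i)=1$ | $\alpha_i$ |
| $P_j\sim P_l$ and $Q_j\sim Q_l$ | $\beta_i\alpha_j\alpha_l$ |
| $P_j\sim P_l$ | $\alpha_j\alpha_l$ |
| $Q_j\sim Q_l$ | $\beta_iS_i$ |
| $P_1\sim P_2\sim P_3$ | $\alpha_1\alpha_2\alpha_3$ |
| $Q_1\sim Q_2\sim Q_3$ | $\sum_i(1+\alpha_i)\beta_j\beta_l+(1+\tau^2)\beta_1\beta_2\beta_3$ |

The term with $\tau^2=w_1w_2w_3$ comes from the empty triangle. The half-turn fixes the first three rows and exchanges the fourth and fifth, whose weights agree. Since $\tau^2=\prod(1+\alpha_i^{-1})$, equality of the last two weights is the polynomial identity

$$S_1S_2S_3=\sum_i\alpha_i(1+\alpha_i)S_i+\prod_i\alpha_i+\prod_i(1+\alpha_i).$$

In elementary symmetric polynomials of the $\alpha_i$, both sides equal $(1+e_1)^2+(1+e_1)e_2-e_3$.

*Four occupied legs.* At a vertex with exactly one empty leg, the side of $O$ collinear with that leg is occupied and the other side is empty. It follows that the two empty legs are collinear, or flank some $P_i$, or flank some $Q_i$. In the collinear case there is one configuration. Its two paths cut off $P_i$ and $Q_i$, so its class is fixed by the half-turn.

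Suppose the empty legs flank $Q_i$. Then vertices $j,l$ are single arcs. The crossing class has weight $w_i\alpha_j\alpha_l$, and the class $Q_j\sim Q_l$ has weight $w_i\alpha_j\alpha_l\beta_i$.

Suppose they flank $P_i$. Then the crossing class has weight $w_i\beta_iS_i$, and the class $P_j\sim P_l$ has weight $w_i\beta_i\alpha_j\alpha_l$. These match the previous two weights. The third class matches because the totals do: before normalization, this is the identity

$$[\tau][z_iz_j][z_iz_l]=[\tau]^2[z_i]+[\tau][z_j][z_l].$$

*At most two occupied legs.* Only total weights matter. They are unchanged when occupied and empty edges are exchanged, so these cases follow from the previous ones. ∎

## 3. The transfer-matrix

### 3.1. Space of states

Take a cylinder with $L=2M+1\ge3$ columns of rapidities $x_1,\dots,x_L>0$, and put $\xi=\tau^2$. In a row of rapidity $x$, the vertex in column $j$ has $z=\sqrt{x/x_j}$ and $w=\tau/z$. On the universal cover, $F_i$ denotes the face between columns $i$ and $i+1$ at a given level.

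A *diagram* is a configuration on finitely many rows whose only occupied bottom edge is in column $L$. Define its height function on the cover by

$$H(F)=\min_{i\in\mathbb Z}\big\{\lfloor i/L\rfloor+d(F_i^{\rm bot},F)\big\}.$$

The path entering at the bottom must leave at the top. Signed crossings of its lifts define a function that is $1$-Lipschitz for $d$, equals $\lfloor i/L\rfloor$ on the bottom, and increases by $1$ over a period. Hence $H$ is finite and $H(F_i^{\rm bot})=\lfloor i/L\rfloor$. The same function shows that

$$\text{a closed route winding }m\text{ times costs at least }|m|.\tag{3.1}$$

Adding rows changes $H(F_0^{\rm top})$ by an increment $\Delta H$. Say that two diagrams have the same *state* if they have the same occupied top edges and the same $\Delta H$ under every continuation.

There are finitely many states. Indeed, a route splits into pieces below and above the current top. So the state is determined by the top pattern, the differences of $H$ along the top, and the integers

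$$\min_m\{d(F^{\rm top}_{i+mL},F^{\rm top}_j)+m\}\in[-L,L],\qquad0\le i,j<L.$$

These data also show that every diagram whose only occupied top edge is in column $L$ has the state $\mathsf s_0$ of the diagram with no rows.

Fix $t=e^\gamma>0$. The transfer-matrix acts on functions of the state by

$$(T(x)\phi)(\mathsf s)=\sum_{\rm rows}\mathrm{weight}\cdot t^{\Delta H}\,\phi(\mathsf s'),$$

where $\mathsf s'$ is the new state. A row has an even number of single-arc vertices, so $T(x)$ is a Laurent polynomial in $x$.

### 3.2. Functional relations

Set

$$D(x)=\xi^L\prod_{j}\Big(1-\frac x{\xi x_j}\Big)\Big(1-\frac{x_j}{\xi x}\Big).$$

This is the product over the columns of the scalars in Lemma 2.1.

**Proposition 3.1.** *The operators $T(x)$ commute, and*

$$T(x_j)T(\xi x_j)=D(x_j),\qquad \prod_jT(x_j)=t^{-1}\prod_{i,j}\tau\Big(1-\frac{x_i}{\xi x_j}\Big).\tag{3.2}$$

*Proof.* Between two rows of generic rapidities $x,x'$, insert a bigon with parameters $(x/x')^{\pm1/2}$. Move one of its vertices around the cylinder by Proposition 2.2, and remove the new bigon. This exchanges the rows.

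In $T(x_j)T(\xi x_j)$, the two vertices of column $j$ have $z=1$ and $w=1$. They join the two rows in a U-turn, which forms a bigon with column $j-1$. Lemma 2.1 pulls the U-turn through all the other columns. The identity remains, with the factor $D(x_j)$.

In $T(x_j)$, line $j$ travels once around the cylinder to the right, and there is a factor $[\tau]$. Stack these rows in the order $j=L,\dots,1$. When line $j$ starts, it recrosses lines $j+1,\dots,L$, which have just crossed it, and Lemma 2.1 removes these nested bigons. Thus each pair of lines contributes one unitarity scalar. A full rotation remains, which preserves the state and has $\Delta H=-1$. ∎

### 3.3. The leading eigenvalue

**Proposition 3.2.** *Let all $x_j\in[1,\tau]$. The $T(x)$ have a common positive eigenfunction. Its eigenvalue $\Lambda(x)$ is continuous in $(\tau,t,x_j)$ and satisfies:*

*(a) $\Lambda$ is a linear combination of $x^{-M-1},\dots,x^{M}$;*

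*(b) $\Lambda(x)\Lambda(\xi x)-D(x)$ is divisible by $\prod_j(x-x_j)$.*

*Proof.* For $\tau<x<\xi$ all weights are positive. We check that $T(x)$ is then irreducible. Consider rows in which all vertices but one join S to E and W to N. They rotate the occupation pattern and can make any replacement $11\leftrightarrow00$ of neighbouring edges. A pair $00$ can be moved anywhere, since $001\to111\to100$. An odd cyclic word of length at least $3$ has two equal neighbours. By induction, all patterns with an odd number of ones communicate, so every state leads to $\mathsf s_0$.

The Perron–Frobenius theorem and commutativity give the eigenfunction $\phi$ and the continuity. Part (b) follows from (3.2) for distinct $x_j$, and in general by continuity.

For (a), use $\Lambda(x)\phi(\mathsf s_0)=(T(x)\phi)(\mathsf s_0)$. The first $L-1$ vertices have an empty bottom edge, so their weights have degree between $-1$ and $1$ in $x^{1/2}$. The last has degree between $-2$ and $2$. Degree $2$ occurs only for the crossing and for the arcs NE, SW.

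These two choices give the same $H$ under every continuation. To see this, call the two height functions $H^\times\ge H^{\rm arcs}$, and let $F$ be the face northwest of the vertex. The arcs only add a free passage from $F$ to $F_L^{\rm bot}$, where both functions equal $1$. So

$$1=H^{\rm arcs}(F)\le H^\times(F)\le H^\times(F^{\rm bot}_{L-1})+1=1.$$

The passage therefore joins two faces of equal $H^\times$, and adding it changes nothing.

We may thus add the two weights. Their sum $[z][w]+[z]/w=\tau(1-z^{-2})$ has no term of degree $2$, which proves (a). ∎

Now take $L_1$ rapidities equal to $1$ and $L_2$ equal to $\tau$. In rows of rapidity $\tau$, the former columns are isotropic and the latter have $z=1$. So $n$ such rows form the cylinder of Section 1.4.

Each odd bottom pattern is the top of some diagram. Attaching that diagram gives $H(F_0^{\rm top})=X_n+nf(\sigma)+O_L(1)$. Since $\phi>0$, the limit $\psi$ exists and

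$$\psi(\gamma)=\log\frac{\Lambda(\tau)|_{t=e^\gamma}}{\Lambda(\tau)|_{t=1}}-\gamma f(\sigma).\tag{3.3}$$

## 4. Solution of the functional relations

To identify the right solution we will deform $\tau$. Fix $\theta>1$, give the rapidities $1$ and $\theta$ multiplicities $L_1\ge L_2$, and let $\tau\ge\theta$ vary. Constants depend only on $\theta$, and $L$ is large. Theorem 1.2 concerns $\tau=\theta$.

### 4.1. An elliptic kernel

Define

$$h(u)=\prod_{m\ge0}\frac{1-u\xi^{-2m-1}}{1-u\xi^{-2m-2}},\qquad g(u)=\frac{1-u}{h(u)h(1/u)},\qquad \chi(u)=\frac{ug'(u)}{g(u)}-\frac12 .$$

Then $h(u)h(u/\xi)=1-u/\xi$ and $g(u)g(\xi u)=-\xi u$. Also $\chi(\xi u)=\chi(1/u)=-\chi(u)$. Expanding the logarithms gives

$$\chi(u)=\sum_{m\in\mathbb Z}\frac{u^m}{1+\xi^m}\qquad(1<|u|<\xi).\tag{4.1}$$

The odd elliptic functions $2\chi(-e^u)$ and $f(u)$ have the same periods, poles and residues, so they coincide. The function

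$$\Xi(u)=\log g(-e^u)-\tfrac u2-\tfrac14\log\xi$$

is even, changes sign under $u\mapsto u+\log\xi$, and has derivative $f/2$. In particular $\Xi(\pm\log\tau)=0$.

Define $s,\sigma,a$ as in Section 1.4, but with $s+\sigma=\log\theta$. Then $c/L\le s\le\frac12\log\theta+O(1/L)$. Put $\rho=e^s$ and $s_j=s-\log x_j$, so that $\sum_jf(s_j)=1$. Let $Y_0(x)$ be the multiple of $x^{-M-1}\prod_jg(x/x_j)$ with $Y_0(-\rho)=1$. Thus

$$Y_0(-\rho e^u)=\exp\Big(-\frac u2+\sum_j\big(\Xi(s_j+u)-\Xi(s_j)\big)\Big).\tag{4.2}$$

**Lemma 4.1.** *For $x=-\rho e^{i\varphi}$ with $|\varphi|\le\pi$,*

$$|Y_0|\le e^{-cL\varphi^2},\qquad Y_0=e^{-a\varphi^2/2}+O(L^{-1/2}e^{-cL\varphi^2}).$$

*For a small fixed $\epsilon>0$, one has $|Y_0|\ge e^{cL}$ on the circles $\mathcal C_\pm=\{|x|=\rho(\xi e^{-\epsilon})^{\pm1}\}$.*

*Proof.* The function $\operatorname{sn}$ maps the rectangle $(-K,K)\times(0,K')$ onto the upper half-plane. Hence, for real $|u|\le\log\tau$, the function $\operatorname{Re}\Xi(u+i\varphi)$ is maximal at $\varphi=0$. For the $L_1\ge L/2$ terms with $s_j=s$, the maximum is strict and nondegenerate. This is uniform by compactness in $(s,1/\xi)$, since $g(u)=1-u$ at $1/\xi=0$. The linear term in the exponent of (4.2) vanishes, so Taylor's formula gives the first two claims.

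On $\mathcal C_\pm$, antiperiodicity gives

$$\log|Y_0|\ge-\log\tau-\sum_j\big(\operatorname{Re}\Xi(s_j\mp\epsilon+i\varphi)+\Xi(s_j)\big).$$

Concavity of $f$ gives $\Xi(0)\le-\frac A4\log\tau$. Convexity of $\Xi$ then bounds each summand with $s_j=s$ above by $-c\log\tau$. The other summands are at most $C\epsilon$. ∎

### 4.2. An a priori estimate

Let $Y(x)=\Lambda(x)\Lambda(\xi x)/D(x)-1$. Call $(\tau,t)$ *regular* if $|Y|\le\frac12$ on $|x|=\rho$, and $\Lambda$ has no zeros and zero winding number in the annulus $\rho\le|x|\le\xi\rho$.

For a regular pair, write $G=\log(1+Y)=\sum G_mx^m$ on $|x|=\rho$, and

$$\langle\,\cdot\,\rangle=\frac1{4\pi}\int_{-\pi}^{\pi}(\,\cdot\,)\,G(-\rho e^{i\varphi})\,d\varphi .$$

The function $\Lambda_0(x)=\tau^L\prod_jh(x_j/x)\,h(x/(\xi x_j))$ satisfies $\Lambda_0(x)\Lambda_0(\xi x)=D(x)$. Hence $\lambda=\Lambda/\Lambda_0$ has $\log\lambda(x)=\sum G_mx^m/(1+\xi^m)$ in the annulus. By (4.1),

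$$\log\lambda(x)=\langle f(\log(x/\rho)-i\varphi)\rangle\qquad(\rho<x<\xi\rho).\tag{4.3}$$

The relations (3.2) give $\lambda(1)\lambda(\xi)=1$ and $\prod_j\lambda(x_j)=t^{-1}$. Therefore

$$\gamma=\Big\langle\sum_jf(s_j+i\varphi)\Big\rangle.\tag{4.4}$$

**Lemma 4.2.** *If $(\tau,t)$ is regular, there is a real $y$ such that*

$$Y(-\rho e^{i\varphi})=y\,e^{-a\varphi^2/2}+O(L^{-1/2}e^{-cL\varphi^2}).\tag{4.5}$$

*Moreover, $\gamma=\langle1\rangle+O(e^{-cL})$.*

*Proof.* By Proposition 3.2(a) and regularity, $\Lambda(x)=b\,U(x)V(x/\xi)$ for a constant $b$. Here $U$ is a polynomial in $1/x$ of degree at most $M+1$, with zeros in $|x|<\rho$. The polynomial $V$ has degree at most $M$ and zeros in $|x|>\rho$. Both have constant term $1$. Then $1+Y=UV/\Omega$, where

$$\Omega(x)=\frac{D(x)}{b^2U(\xi x)V(x/\xi)}$$

is holomorphic between $\mathcal C_-$ and $\mathcal C_+$. Separating the positive and negative powers in $\log\Lambda=\log\Lambda_0+\log\lambda$ gives

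$$\Omega(x)=e^{-\eta(x)}\prod_jh(x/x_j)h(x_j/x),\qquad \eta(x)=G_0+\sum_{m\ne0}\frac{G_mx^m}{1+\xi^{|m|}}.$$

The function $\eta$ is uniformly bounded between the two circles.

Put $\Pi(x)=x^{-M-1}\prod_j(1-x/x_j)$. Then $\Pi/\Omega$ is a constant multiple of $Y_0e^\eta$, so

$$\frac{Y}{Y_0e^{\eta}}={\rm const}\cdot\frac{UV-\Omega}{\Pi}={\rm const}\cdot\frac{UV}{\Pi}-\frac{e^{-\eta}}{Y_0}.$$

By Proposition 3.2(b), this function is holomorphic between the circles. Compute its positive Laurent coefficients on $\mathcal C_+$ and its negative ones on $\mathcal C_-$. The rational function $UV/\Pi$ contributes nothing, since it is finite at $0$ and $\infty$ and all its poles lie between the circles. The last term is exponentially small there by Lemma 4.1. Hence, on $|x|=\rho$,

$$Y=(y+O(e^{-cL}))\,Y_0e^\eta$$

with $y$ real. Evaluating at $-\rho$ shows that $y$ is bounded. Thus $|G|\le Ce^{-cL\varphi^2}$, which gives $\eta=O(L^{-1/2})$ and (4.5).

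By (4.4) and (4.2),

$$\gamma-\langle1\rangle=\frac1{2\pi i}\oint G\,d\log Y_0 .$$

We have $\oint G\,d\eta=0$, because the terms $m$ and $-m$ cancel. So we may replace $d\log Y_0$ by $d\log(Y_0e^\eta)$. Replacing $G$ by $\log(1+yY_0e^\eta)$ then makes an exponentially small error, since $d\log Y_0/d\varphi=O(L^2)$. The resulting form is the exact differential $-d\,\mathrm{Li}_2(-yY_0e^\eta)$. ∎

Expanding the logarithm and using (4.5), we obtain

$$\gamma=\frac{-\mathrm{Li}_{3/2}(-y)}{\sqrt{8\pi a}}+O(L^{-1}),\qquad\langle\varphi^2\rangle=\frac{-\mathrm{Li}_{5/2}(-y)}{a\sqrt{8\pi a}}+O(L^{-2}).\tag{4.6}$$

**Lemma 4.3.** *If $c_0$ is small, all pairs with $\tau\ge\theta$ and $|\gamma|\le c_0L^{-1/2}$ are regular.*

*Proof.* By (4.5) and (4.6), a regular pair in this range has $|Y|\le\frac14$ on $|x|=\rho$. As long as $|Y|<1$ there, $\Lambda$ cannot vanish on either boundary circle of the annulus. By the argument principle, regularity is both open and closed in the range. It suffices to find one regular pair.

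Take $t=1$ and $\tau\to\infty$, with $L$ and $x>\theta$ fixed. The vertex states whose weight has order $\tau$ copy the occupation of S to E and of W to N. So the row sums of $T(x)$ are at most $(1+o(1))\tau^L$. Fully occupied rows show that its spectral radius is at least $[\tau]^L$. Hence $\tau^{-L}\Lambda(x)\to1$. The mirror argument gives $\tau^{-L}\Lambda(\xi x)\to1$ for fixed $0<x<1$.

The degrees are bounded, so both limits hold coefficientwise. Thus $\tau^{-L}\Lambda\to1$ uniformly on $1\le|x|\le\theta\xi$, and $Y\to0$ on $|x|=\rho$. ∎

### 4.3. Proof of Theorem 1.2

Take $\tau=\theta$. By (4.4) and Lemma 4.2, the quantity $\langle\sum_jf(s_j+i\varphi)-1\rangle$ is exponentially small. Expand it in $\varphi$. The region away from $\varphi=0$ is exponentially negligible, and $\int|\varphi|^3|G|\,d\varphi=O(L^{-2})$. This gives

$$\langle i\varphi\rangle=\frac{L_1f''(s)-L_2f''(\sigma)}{4a}\langle\varphi^2\rangle+O(L^{-2}).$$

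Expanding (4.3) in the same way,

$$\begin{aligned}\log\lambda(\tau)&=\gamma f(\sigma)-f'(\sigma)\langle i\varphi\rangle-\tfrac12f''(\sigma)\langle\varphi^2\rangle+O(L^{-2})\\&=\gamma f(\sigma)+\kappa\langle\varphi^2\rangle+O(L^{-2}).\end{aligned}$$

Now apply (3.3) and (4.6). ∎

We record the consequence needed later. For $\gamma_0=c_0L^{-1/2}$,

$$\psi(\gamma_0)\le CL^{-3/2},\qquad\psi(-\gamma_0)\le-cL^{-3/2}.\tag{4.7}$$

## 5. Matching the cylinder with the plane

From now on $z=w>1$.

### 5.1. The bond representation

Put spins $\pm1$ on the faces, equal across occupied edges and opposite across empty ones. This is possible on our cylinders, because a staircase crosses an even number of empty edges. After division by $[z]$, the total weight of a spin pattern at a vertex is

$$\delta_1+\delta_2+(\mathsf c-2)\delta_1\delta_2,$$

where $\delta_1,\delta_2$ indicate agreement along the two diagonals.

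Expanding gives a bond model. Each vertex opens one or both diagonals, with weight $(\mathsf c-2)^{\#\text{both}}2^{\#\text{clusters}}$, and the clusters receive independent uniform spins. Call a bond *lone* if the other diagonal is closed. At a fully occupied vertex with a lone bond, with probability $1/z$ draw the two arcs that leave a passage along that bond. Make all remaining fully occupied vertices crossings. This reproduces the weights of Section 1.2.

In the plane, faces and bonds are even or odd. Lone bonds of one parity form the planar dual of the bonds of the other parity. In a box of radius $r$, let $\Phi_r^+$ be the bond measure with even boundary faces wired and odd ones free. Let $\Phi_r^-$ be the opposite choice.

**Theorem 5.1.** *Let $\mathsf c>2$.*

*(a) [ADG, Proposition 1.1] Under $\Phi_r^+$, lone even bonds join the centre to the boundary with probability at most $Ce^{-cr}$.*

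*(b) [DGO, single-edge exponential relaxation] The laws of the bonds at the central vertex under $\Phi^+_r$ and $\Phi_r^-$ differ by at most $Ce^{-cr}$.*

In those papers, lone even bonds and all even bonds are called $\omega_\tau$ and $\omega_{\tau\tau'}$. Our $\Phi^\pm$ are their $\mathrm{ATRC}^{1,1}$ and $\mathrm{ATRC}^{0,0}$, on the self-dual line with $\coth2J=\mathsf c$. By monotonicity, the shape of the box is immaterial.

It follows that the infinite-volume bond measure is unique and has one infinite cluster of each parity. Giving both of them spin $+$ defines $\mathbb P$; see [GP, RS]. This measure is invariant under all lattice symmetries.

### 5.2. A local sampling rule

A *band* is a region of the cylinder between two lines parallel to $p$, wide enough to contain a closed route around it.

**Lemma 5.2.** *For each large $r$ there is a translation-invariant rule that reads i.i.d. variables within distance $Cr$ of a vertex, and either returns a vertex state or fails. It has the following properties.*

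*(a) In the plane it can be coupled with $\mathbb P$ so that it fails or disagrees at a given vertex with probability at most $Ce^{-cr}$.*

*(b) On a cylinder with $L\gg r$, it can be coupled with the measure of Section 1.4 so that they agree on every band that contains no failure and is at distance at least $Cr$ from the ends.*

*(c) A route $\Gamma$ that meets no failure has diameter at most $Cr(|\Gamma|+1)$.*

*Proof.* We sample the bonds first and then the spins.

*Bonds.* Order the bond states at a vertex by odd only $<$ both $<$ even only. Given the other vertices, the consecutive ratios of conditional probabilities are

$$(\mathsf c-2)\cdot(1\text{ or }\tfrac12)\qquad\text{and}\qquad(\mathsf c-2)^{-1}\cdot(1\text{ or }2).$$

The value $1$ occurs when the two even faces, respectively odd faces, are connected without the bond between them. Such a connection is implied by one inside a surrounding box, and it implies one when the boundary of that box is wired. This remains true on the cylinder, where parity is only locally defined.

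Run heat-bath dynamics from time $-\infty$ with common clocks and uniform marks, updating by inverse distribution functions. In the box of radius $r$ around a vertex, the stationary dynamics on the whole domain stays between those of $\Phi^-_r$ and $\Phi^+_r$. By Theorem 5.1(b), these two agree at the centre at time $0$, except with probability $Ce^{-cr}$. In that case call the vertex *determined*. We always list the three states in the same geometric order, so that the rule does not depend on parity.

*Spins.* The rule succeeds at $v$ if all vertices within $30r$ are determined and no path of lone bonds there has diameter $r$ or more. By Theorem 5.1, failure has probability at most $Ce^{-cr}$.

Call a cluster *large* if its diameter is at least $10r$. On success, planar duality shows that exactly one large cluster of each parity comes within $20r$ of $v$. Each contains a circuit around $v$ within distance $4r$. Give large clusters spin $+$, and give each other cluster the sign of a coin at its lexicographically first face. Then resolve $v$ as in Section 5.1.

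In the plane, these two large clusters are infinite unless a long lone circuit surrounds $v$. This proves (a).

In a band without failures, the large clusters seen from neighbouring vertices coincide. Going around the cylinder exchanges the parities, because $L$ is odd. So all these clusters are one. To sample the true spins, give large clusters independent signs, and give each small cluster its coin times the spin of the nearest large cluster. This has the correct law. On the band it agrees with the rule up to an overall sign, which proves (b).

Finally, the spin of a face times $(-1)^{\rm parity}$ is constant along a route of cost zero. Diagonal passages follow lone bonds, so a route cannot leave a circuit of bonds without visiting one of its faces. A route of cost zero therefore cannot leave both an even and an odd circuit of spin $+$. This proves (c). ∎

## 6. Geodesics in the plane

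Fix a large $N$ and put $r=\lceil\log^2N\rceil$. Call an event *negligible* if its probability is $O(N^{-m})$ for every $m$. Polynomially many such events may be discarded at once.

We work with the field of Lemma 5.2, in the plane or on an infinite cylinder, and within distance $N^2$ of the origin. Up to a negligible event it has no failures there, and in the plane it agrees with $\mathbb P$. Throughout, $L$ is odd and $r^{20}\le L\le N$.

Call $(p,\ell)$ *admissible* if it is the image under a lattice symmetry of a pair from Section 1.4. For each $L$, the admissible $\ell$ are $O(1/L)$-dense in $\mathcal E$. The *level* $\nu(x)=\ell(x)-p\cdot x/|p|^2$ is well defined on the cylinder, and $\nu=\ell+O(1/L)$.

### 6.1. Crossing a band

**Lemma 6.1.** *Consider a band across which the level changes by $n\le L^{3/2}$. Outside a negligible event, its cheapest crossing costs $n+O(r^2\sqrt L)$.*

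*Proof.* Suppose that, with probability at least $N^{-m}$, the band has no failure and has a crossing of cost below $n-r^2\sqrt L$. By Lemma 5.2(c), its displacement is $O(rL^{3/2})$. So its excess is at most $-r^2\sqrt L+Cr\sqrt L$. Fixing its endpoints reduces the probability by at most a factor $N^C$.

Stack $j$ translates of this event, with gaps of width $Cr$, so that consecutive crossings can be joined at cost $O(r)$. The events are independent. By Lemma 5.2(b), a cylinder with $O(jL^{3/2})$ rows has $X\le-\frac12jr^2\sqrt L+O_L(1)$ with probability at least $N^{-j(m+C)}$. Letting $j\to\infty$ and using (4.7) gives $\frac12c_0r^2\le(m+C)\log N+C$. This is false for large $N$.

Suppose instead that, with probability at least $N^{-m}$, there is no failure and every crossing costs more than $n+r^2\sqrt L$. Stack $j$ bands again. By (3.1), erasing loops does not increase the excess, so $X$ is attained by a simple route $\Gamma$. It has $|\Gamma|\ge j(n+r^2\sqrt L)$ and makes $O(jrL)+O_L(1)$ steps outside the bands. Its displacement is therefore at most $Cr(|\Gamma|+jrL)+O_L(1)$. Replacing $\ell$ by $\nu$, we get

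$$X\ge(1-Cr/L)|\Gamma|-j(n+Cr^2)-O_L(1)\ge\tfrac12jr^2\sqrt L-O_L(1).$$

This contradicts (4.7) in the same way. ∎

### 6.2. A lower bound for all routes

Fix $\ell_0\in\mathcal E$. Let $x\mapsto x^\perp$ be the unit linear form tangent to $\mathcal E$ at $\ell_0$. It vanishes on the ray where $\ell_0=\mu$.

If $(p,\ell)$ is admissible and $\ell$ is close to $\ell_0$, then $|p^\perp|\ge cL$. So for a small fixed $\epsilon$, any *strip* $|x^\perp-b|\le2\epsilon L$ embeds in the cylinder together with its $Cr$-neighbourhood. The field in a strip has the same law in the plane and on all such cylinders.

**Lemma 6.2.** *Outside a negligible event, every route $\Gamma$ with displacement $\Delta$ satisfies*

$$\ell_0(\Delta)\le(1+Cr^7/L)\,|\Gamma|+Cr^2\sqrt L.\tag{6.1}$$

*If $x^\perp$ moves by more than $\epsilon L$ from its initial value along $\Gamma$, the last term can be replaced by $-cr^3\sqrt L$. Both statements hold in the plane and in the lifts of the above cylinders.*

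*Proof.* First let $\Gamma$ lie in a strip. Choose two admissible pairs with levels

$$\nu_\pm(x)=\ell_0(x)\pm r^3L^{-1/2}x^\perp+O(r^6|x|/L).$$

If $\nu_\pm(\Delta)>0$, then $\Gamma$ crosses $\lceil\nu_\pm(\Delta)L^{-3/2}\rceil$ consecutive bands of equal height. Apply Lemma 6.1 to each, and use $|\Delta|\le Cr(|\Gamma|+1)$. This gives

$$\ell_0(\Delta)+r^3L^{-1/2}|\Delta^\perp|\le(1+Cr^7/L)|\Gamma|+Cr^2\sqrt L.$$

Cut a general route each time $x^\perp$ has changed by $\epsilon L$, and sum over the pieces. Each complete piece contributes at least $\epsilon r^3\sqrt L$ on the left, which dominates its error $Cr^2\sqrt L$. ∎

### 6.3. Nearly optimal routes

**Lemma 6.3.** *Let $I$ be a segment of length $n\in[r^{30},N]$. Outside a negligible event, there is a route within distance $r^5n^{2/3}$ of $I$ whose ends are within that distance of the ends of $I$. Any two of its faces $x,y$ satisfy*

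$$d(x,y)\le\mu(y-x)+r^4n^{1/3}.$$

*Proof.* Let $u$ be the displacement of $I$, and choose $\ell_0$ with $\ell_0(u)=\mu(u)$. Take $L\approx(r^5n)^{2/3}$ and an admissible pair with $\ell=\ell_0+O(1/L)$.

By Lemma 6.1, a band of height $\mu(u)$ has a crossing with $|\Gamma|\le\ell_0(\Delta)+Cr^2\sqrt L$. Here $r^7|\Gamma|/L=O(r^2\sqrt L)$. The second part of Lemma 6.2 therefore confines $\Gamma$ to one of boundedly many strips covering the band. So some fixed strip contains such a crossing with probability at least $c$.

This event has the same probability in the plane. Place $r$ independent translates of it side by side along $\ker\ell_0$, within distance $CrL\le r^5n^{2/3}$ of $I$. Outside a negligible event, one of them occurs.

For faces $x,y$ on the resulting route, apply (6.1) to the parts before $x$ and after $y$. The middle part then costs at most $\ell_0(y-x)+Cr^2\sqrt L$, which proves the bound. ∎

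### 6.4. Proof of Theorem 1.1

Choose $\ell_0$ with $\ell_0(v)=\mu(v)$. Since $\mu$ is smooth, for $x$ close to the direction of $v$ we have

$$\mu(x)\le\ell_0(x)+C(x^\perp)^2/|x|.\tag{6.2}$$

**Part (i).** A geodesic costs at most $2N$. So (6.1) with $L\approx N^{2/3}$ gives $d(0,v)\ge\mu(v)-Cr^7N^{1/3}$.

For the upper bound we build a zigzag. List in increasing order the numbers $t_i$ of the form $2^{-j}N$ or $N-2^{-j}N$, where $j\ge1$ and $2^{-j}N\ge r^{30}$. Put $n_i=\min(t_i,N-t_i)$. Let $P_i$ be the point $t_iv/N$ moved perpendicularly by $(-1)^ir^6n_i^{2/3}$. Prolong each segment $[P_i,P_{i+1}]$ by its own length at both ends, and apply Lemma 6.3 to it.

Consecutive segments cross at $P_i$ at an angle of order $r^6n_i^{-1/3}$. The corresponding routes stay within $Cr^5n_i^{2/3}$ of them. So the routes share a face $Q_i$ with $|Q_i-P_i|=O(n_i/r)$ and $Q_i^\perp=O(r^6n_i^{2/3})$. By Lemma 6.3 and (6.2),

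$$d(Q_i,Q_{i+1})\le\ell_0(Q_{i+1}-Q_i)+Cr^{12}n_i^{1/3}.$$

The first and last $Q_i$ are within $O(r^{30})$ of $0$ and $v$. Summing the geometric series gives

$$|d(0,v)-\mu(v)|\le Cr^{12}N^{1/3}.\tag{6.3}$$

Finally, apply the second part of Lemma 6.2 with $L\approx r^{19}N^{2/3}$. In view of (6.3), every geodesic stays within $r^{19}N^{2/3}$ of $\mathbb Rv$.

**Part (ii).** Take $L\approx r^{20}N^{2/3}$ and an admissible pair with $\ell=\ell_0+O(1/L)$. Then $\ell(v)=\mu(v)+O(N/L^2)$.

By (i), outside a negligible event a geodesic lies in a strip that embeds in the cylinder. So, under the cylinder measure, the expected distance between lifted faces $x$ and $x+v$ far from the ends is at most $\mathbb E\,d(0,v)+o(1)$. Concatenating $j$ such steps in a cylinder with $n\asymp jN$ rows gives

$$\mathbb EX_n\le j\big(\mathbb E\,d(0,v)-\mu(v)+o(1)\big)+O_N(1).$$

By Jensen's inequality and (4.7),

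$$\liminf_n\mathbb EX_n/n\ge-\psi(-\gamma_0)/\gamma_0\ge c/L.$$

Hence $\mathbb E\,d(0,v)-\mu(v)\ge cr^{-20}N^{1/3}$.

**Part (iii).** Put $j=r^{51}$ and $n=Nr^{-180}$. We may assume that the bounds proved in (i) hold for all pairs of faces at distance at least $cn$.

On a geodesic from $0$ to $jv$, let $x_i^-,x_i,x_i^+$ be the first faces where $\ell_0$ reaches $i\mu(v)-n$, $i\mu(v)$ and $i\mu(v)+n$, for $0<i<j$. Round $x_i$ to a point $x_i'$ of the grid $\lfloor n^{2/3}\rfloor\mathbb Z^2$, and put $x_0'=0$ and $x_j'=jv$.

By (i), the point $x_i'$ is within $Cr^{19}n^{2/3}$ of the segment $[x_i^-,x_i^+]$. By (6.3) and the smoothness of $\mu$, rerouting through it costs at most $Cr^{38}n^{1/3}$ extra. Since $\sum_i\mu(x_i'-x'_{i-1})\ge\mu(jv)$, we obtain

$$\sum_{i=1}^j\big(d(x'_{i-1},x'_i)-\mu(x'_i-x'_{i-1})\big)\le Cr^{12}(jN)^{1/3}+Cjr^{38}n^{1/3}\le Cjr^{-22}N^{1/3}.$$

By (i), each $x_i'$ lies within $r^CN^{2/3}$ of $iv$, so only $r^C$ pairs can appear in the sum. Hence there is a deterministic $v'$ with $|v'-v|\le r^CN^{2/3}$ such that

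$$\mathbb P\big(d(0,v')-\mu(v')\le Cr^{-22}N^{1/3}\big)\ge r^{-C}.$$

Comparing this with (ii) for $v'$ proves (iii). ∎
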